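\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\renewcommand{\L}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Wo}{\W^{1,2}_{0,\sigma}(\Omega)}
\newcommand{\Vo}{V_{\mathrm{o}}}
\newcommand{\Io}{I_{\mathrm{o}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Id}{Id}
\numberwithin{equation}{section}

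\title[Singular times of Leray--Hopf solutions]{Singular times of Leray--Hopf solutions\\ in three-dimensional bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Navier--Stokes equations with no-slip boundary condition and without external force. In every bounded domain of $\IR^3$, the singular times of a Leray--Hopf solution form a set of Hausdorff dimension at most $1/2$. We prove that this bound is optimal. For each $\eps>0$, we construct a domain, with smooth boundary outside a Cantor set, and a solution with smooth initial velocity whose singular times have dimension at least $1/2-\eps$. The same solution shows that the exponent $1$ in the covering bound of Caffarelli, Kohn, and Nirenberg and the time integrability given by the energy inequality cannot be improved in general domains.
\end{abstract}
\maketitle

\section{Introduction}

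\noindent Consider the Navier--Stokes equations
\begin{align}\label{NS}
\left\{\begin{aligned}
u'-\Delta u+(u\cdot\nabla)u+\nabla\phi&=0&&\text{in }(0,\infty)\times\Omega,\\
\dv u&=0&&\text{in }(0,\infty)\times\Omega,\\
u&=0&&\text{on }(0,\infty)\times\partial\Omega,\\
u(0)&=u_0&&\text{in }\Omega
\end{aligned}\right.
\end{align}
in a bounded domain $\Omega\subset\IR^3$. Let $\L^2_\sigma(\Omega)$ and $\Wo$ be the closures of the solenoidal test fields $\C^\infty_{c,\sigma}(\Omega)$ in $\L^2$ and $\W^{1,2}$. We write $\IP$ for the Helmholtz projection and $A$ for the Stokes operator on $\L^2_\sigma(\Omega)$. A \emph{Leray--Hopf solution} is a weak solution in $\L^\infty(0,\infty;\L^2_\sigma(\Omega))\cap\L^2(0,\infty;\Wo)$ that satisfies the energy inequality starting from $0$ and from almost every later time~\cite{Leray,Hopf}. A time $t>0$ is \emph{singular} if $\|\nabla u\|_{\L^2}$ is not essentially bounded in any neighborhood of $t$.

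Planar flows have no singular times, and Gabel and Tolksdorf~\cite[Thm.~1.7]{GT} used the $\L^p$-theory of the Stokes operator to establish higher regularity for them in Lipschitz domains. In three dimensions, the linear theory in nonsmooth domains is by now far advanced~\cite{Shen12,GS,Shen26}, but for~\eqref{NS} it yields local or small solutions only~\cite{Tolksdorf}. For large data, three restrictions on the singularities are classical.

First, every $u_0\in\Wo$ launches a \emph{strong} solution, continuous with values in $\Wo$, which lives at least for the time $c\|\nabla u_0\|_{\L^2}^{-4}$ and is unique among Leray--Hopf solutions. This local theory needs no regularity of $\partial\Omega$, see~\cite{Heywood,Monniaux,Sohr}. By the argument of Leray~\cite{Leray} and Scheffer~\cite{Scheffer76}, the singular times therefore have vanishing $1/2$-dimensional Hausdorff measure in every domain. Second, a covering argument shows that the points $(t,x)$ with
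\begin{align}\label{CKN}
\limsup_{\varrho\to0}\frac1\varrho\int_{t-\varrho^2}^{t+\varrho^2}\int_{B(x,\varrho)\cap\Omega}|\nabla u|^2>0
\end{align}
have vanishing one-dimensional parabolic measure. This is the source of the exponent $1$ in the theorem of Caffarelli, Kohn, and Nirenberg~\cite{CKN}. Third, $u$ lies in $\L^2(\L^6)$ and, in smooth domains, in $\L^1(\L^\infty)$~\cite{FGT}. Both spaces are on the line $1/s+3/q=1$.

Examples of large singular sets have so far required a change of the problem. Scheffer~\cite{Scheffer87} produced nearly one-dimensional singular sets for the Navier--Stokes \emph{inequality}. The solutions of Buckmaster, Colombo, and Vicol~\cite{BCV} have fractal sets of singular times, but they are not in the Leray--Hopf class. Galdi and Gazzola~\cite{GG} obtained countably many blow-up times by means of a rough force. The recent blow-up construction of OpenAI~\cite{OpenAI}, see also~\cite{LR}, uses a smooth force. Our main result shows that all three exponents are optimal for the equations~\eqref{NS} themselves.

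\begin{theorem}\label{main}
Let $0<\eps<1/2$. There exist a bounded domain $\Omega\subset\IR^3$, a compact set $\cK\subset\partial\Omega$ of Hausdorff dimension in $(1-\eps,1)$ such that $\partial\Omega\setminus\cK$ is of class $\C^\infty$, and a non-empty open set $\mathcal U\subset\Wo$ such that, for every $u_0\in\mathcal U$, there is a Leray--Hopf solution $u$ to~\eqref{NS} with the following properties.
\begin{enumerate}[label=\normalfont{(\roman*)}]
\item The singular times of $u$ in $(0,1]$ have Hausdorff dimension at least $1/2-\eps$.
\item For every $x\in\cK$, there is a time $t\in(0,1]$ such that~\eqref{CKN} holds and $u$ is unbounded in each neighborhood of $(t,x)$. Distinct points belong to distinct times.
\item $u\notin\L^s(0,1;\L^q(\Omega))$ if $1\le s<\infty$ and $(1+\eps)/s+3/q\le1$. In particular, $\nabla u\notin\L^{2+2\eps}(0,1;\L^2(\Omega))$.
\end{enumerate}
\end{theorem}

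Being open, $\mathcal U$ contains elements of $\C^\infty_{c,\sigma}(\Omega)$. Weak--strong uniqueness gives the following corollary.

\begin{corollary}
For every $u_0\in\mathcal U$, the strong solution to~\eqref{NS} has a lifespan $T\le1$, and $\|\nabla u(t)\|_{\L^2}\to\infty$ as $t\to T$.
\end{corollary}

\begin{remark}
The singularities are a nonlinear effect, since $\|\nabla\e^{-tA}u_0\|_{\L^2}$ is non-increasing. However, those that we detect lie on $\cK$, where $\partial\Omega$ is not Lipschitz. The theorem makes no assertion about Lipschitz or smooth domains or about $\IR^3$, and we do not reach $\eps=0$.
\end{remark}

The domain is a tree of blocks $\Omega_\omega$, indexed by the finite words $\omega$ in $N$ letters. The block $\Omega_\omega$ is a copy of the first one, shrunk by the factor $\lambda^{|\omega|}$, where
\[
N\coloneqq\lfloor\lambda^{-1+\eps/2}\rfloor
\]
and $\lambda>0$ is small. Theorem~\ref{main} will be deduced from the next result.

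\begin{theorem}\label{cascade}
For every small $\lambda$, the blocks and the set $\mathcal U$ can be chosen such that, for every $u_0\in\mathcal U$, there are a Leray--Hopf solution $u$, a constant $c>0$, and compact intervals $\cJ_\omega\subset[0,1]$ of length $\lambda^{2|\omega|}$ with the following properties. The intervals $\cJ_{\omega1},\dots,\cJ_{\omega N}$ are disjoint subsets of $\cJ_\omega\setminus\{0\}$, and
\begin{align}\label{lower}
\int_{\cJ_\omega}\int_{\Omega_\omega}|u|\ge c\lambda^{4|\omega|},\qquad|\omega|\ge1.
\end{align}
\end{theorem}

Each block is a hydraulic circuit. It stores a pressure impulse as momentum in long pipes, waits, and releases it abruptly to its $N$ children at $N$ different times. The idea of a self-replicating machine with a delayed and abrupt transfer of energy is due to Tao~\cite{Tao}, who realized it for an averaged equation. Branching to a Cantor set goes back to~\cite{Scheffer87}. Inductive storage, opening switches, and bridge circuits are borrowed from electrical engineering. Friction is produced by tiny balls, as in the work of Cioranescu and Murat~\cite{CM} and Allaire~\cite{Allaire}. Our contributions are a laminar flow that acts as an adjustable time switch and a localized energy identity that separates the blocks.

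\section{An overview of the construction}

\subsection{A circuit that reproduces its input}
Fix the numbers
\[
r=10^{-2},\quad\tau=1/40,\quad\gamma=2000,\quad B=10^9,\quad i_0=10^{-3},\quad p_0=10^{-5},
\]
and put $\Gamma\coloneqq\gamma\lambda^{-2}$. Notice that $N\lambda\to0$ as $\lambda\to0$.

\begin{definition}
Let $t_0\ge0$, $H=t_0+1$, $V\in\L^2(0,H)$, and $j_0\in[0,2]$. The pair $(V,j_0)$ is \emph{admissible with window} $[t_0,H]$ if $\|V\|_{\L^2(0,H)}\le B$ and if, for some $t_1\in[t_0,t_0+\tau]$, the function
\[
p(t)\coloneqq j_0\e^{-rt}+\frac9{10}\int_0^t\e^{-r(t-s)}V(s)\,ds
\]
satisfies $|p|\le p_0$ on $[0,t_0)$, $p_0/2\le p\le6/5$ on $[t_0,t_1)$, and $p\ge1$ on $[t_1,H]$.
\end{definition}

A \emph{bridge} joins two input chambers with pressures $\pm V/2$ to two output chambers with pressures $\pm\Vo/2$. Two \emph{coils} with flux $j$ join chambers of equal sign, and two \emph{switches} with flux $i$ and resistance $\Gamma R$ join chambers of opposite sign. The output feeds a \emph{shunt} of resistance $2\Gamma$ and a load that draws the flux $\Io$. With parameters $\kappa\ge1$ and $\alpha\in[1,2]$, the equations on $[0,H]$ read
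\begin{align}\label{circuit}
\left\{\begin{aligned}
j'+rj&=\tfrac12(V-\Vo),&\qquad\Vo&=2\Gamma(j-i-\Io),\\
\tfrac19(i'+ri)+\Gamma Ri&=\tfrac12(V+\Vo)+e,&w'&=\kappa\alpha(Ri-i_0w),
\end{aligned}\right.
\end{align}
with $i(0)=j(0)=j_0$ and $w(0)=0$. Here, $R$ is a measurable function of time that satisfies, for some $L\ge1$,
\begin{align}\label{law}
\begin{gathered}
\tfrac16\min(\e^{-\kappa}+|w|,1)\le R\le1,\\
(8-\lambda)|w|+\e^{-\kappa}/L\le R\le(8+\lambda)|w|+L\e^{-\kappa}\quad\text{if }|w|\le1/L.
\end{gathered}
\end{align}
The error $e$ and the load are subject to
\begin{align}\label{load}
\|e\|_{\L^2(0,H)}\le\lambda,\qquad\|\Io\|_{\L^2(0,t)}\le C_0N\lambda^3\|\Vo\|_{\L^2(0,t)}+\lambda^3,\quad t\le H.
\end{align}
Thus, $R$ grows exponentially with the volume that has passed the switch. When it becomes noticeable, the coils discharge. The bridge nearly doubles the impulse, which compensates for all losses. The following proposition is proved in Appendix~\ref{appA}.

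\begin{proposition}\label{ode}
Given $C_0$, let $\lambda$ be small, let $L\ge1$, and let $\kappa$ be large depending on $\lambda$ and $L$. Suppose that $(V,j_0)$ is admissible with window $\cJ$ and that~\eqref{circuit}--\eqref{load} hold. Then $(\lambda^2\Vo(\lambda^2\,\cdot),0)$ is admissible with a window $\cJ_{\mathrm o}$ such that $\lambda^2\cJ_{\mathrm o}\subset\cJ\cap[\lambda^2,\infty)$. For two solutions with the same $(V,j_0)$ and with values of $\alpha$ that differ by at least $1/N$, the intervals $\lambda^2\cJ_{\mathrm o}$ have distance at least $\lambda^2$.
\end{proposition}

\subsection{A laminar flow that acts as a switch}
Write $\langle\cdot\rangle$ for the mean over a period. Fix a smooth $1$-periodic function $m_0$ with $\langle m_0\rangle=1$ that vanishes on $[0,1/2]$ and is positive on $(1/2,1)$. Put $m\coloneqq1+(\e^\kappa-1)m_0$ and
\begin{gather*}
M_\delta(y)\coloneqq\delta^{-2}m(y/\delta),\qquad\beta\coloneqq\alpha\delta^3,\qquad k\coloneqq(1-\beta)/\beta,\\
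\nu\coloneqq\kappa\alpha i_0,\qquad\varsigma\coloneqq9\Gamma\e^{-\kappa}\delta^2,\qquad J_0\coloneqq2\kappa\delta^{-2},
\end{gather*}
where $\delta>0$ is small. Divide space periodically into wide and narrow stripes, bounded by planes $x_1+x_2=\text{const}$, with volume fractions $1-\beta$ and $\beta$. Let the friction be $M=M_\delta(x_2)$ in the wide stripes and $M=\nu$ in the narrow ones. For the Brinkman operator
\[
\mathcal N(U)\coloneqq U'+(U\cdot\nabla)U-\Delta U+MU,
\]
we take $U=(\theta(t,x_2),v(t),0)$ in the wide stripes and $U=(J+kv,-kv,0)$ in the narrow ones. The mean pressure drops per unit length in the two kinds of stripes are denoted by $(E_1,F_1)$ and $(E_2,F_2)$. They depend on $t$ only, and we require
\begin{align}\label{cell}
\left\{\begin{aligned}
&\theta'+v\theta_y-\theta_{yy}+M_\delta\theta=E_1,\qquad\langle\theta\rangle=J-v,\qquad v'+\langle M_\delta\rangle v=F_1,\\
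&(\partial_t+\nu)(J+kv)=E_2,\qquad-(\partial_t+\nu)kv=F_2,\qquad E_1-F_1=E_2-F_2,\\
&\varsigma E+(1-\varsigma)(J'+rJ)=9J_0V_{\mathrm s},\qquad E\coloneqq(1-\beta)E_1+\beta E_2.
\end{aligned}\right.
\end{align}
Here, $\theta$ is $\delta$-periodic, and $\theta=J=J_0j_0$ and $v=0$ at $t=0$. The last line describes a pipe driven by the pressure difference $V_{\mathrm s}$ in which the stripes fill the fraction $\varsigma$ of the length. The drag in the wide stripes drives a flow $v$ across the layers of $M_\delta$, which in turn increases the drag. The next lemma is proved in Appendix~\ref{appB}.

\begin{lemma}\label{switch}
There exists $L$, depending only on $\lambda$, with the following property. Let $\kappa\ge L$ and $\Lambda>0$, and let $\delta$ be small depending on $\lambda$, $\kappa$, and $\Lambda$. If $\|V_{\mathrm s}\|_{\L^2(0,H)}\le\Lambda$, then~\eqref{cell} has a solution such that $(J,v,\theta)$ is bounded in $\W^{1,2}(0,H;\IR^2\times\C^3)$, independently of $H$. Moreover, there are functions $R$, $w$, and $e$ with~\eqref{law} and $\|e\|_{\L^2}\le\lambda$ such that $i\coloneqq J/J_0$ solves the second line of~\eqref{circuit} with $V_{\mathrm s}$ in place of $\frac12(V+\Vo)$.
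\end{lemma}

\subsection{The domain}\label{domain}
After $\lambda$, $\kappa$, and $\delta$, we choose large numbers $P$, $W$, $\ell$, a small number $d$, and a large integer $b$, in this order.

\emph{Pipes.} A switch is a pipe of length $\ell$ whose cross-section is a square of side $W$ with corners rounded at unit scale. In coordinates with $x_1$ along the pipe, its middle part of length $\varsigma\ell$ carries the friction described above, with stripes of period $P$. The remaining part carries the friction $M=r$. A coil has the same length, the same cross-section shrunk by the factor $1/3$, and $M=r$. Let $0\le\zeta_W\le1$ be a test function on the cross-section of a switch, with uniformly bounded derivatives, that equals $1$ at distance at least $2$ from the wall. Our units of flux, pressure, and energy are
\[
Q_0\coloneqq J_0\int\zeta_W,\qquad\Pi_0\coloneqq9\ell J_0,\qquad\cE\coloneqq Q_0\Pi_0.
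\]

\emph{Chambers.} Let $K^\pm$ be the convex sets obtained from the boxes
\[
\{0<x_1<b^8,\ g_0/2<\pm x_2<g_0/2+b^6,\ |x_3|<b^6/2\}
\]
by rounding the edges at unit scale. They carry the friction $M=r$. We call the direction of $x_1$ downward and refer to the parts $x_1<b^6$ and $x_1>b^8-b^6$ as the top and bottom cubes. The top cubes are joined by $b^{12}$ parallel circular tubes of radius $b^{-3}$, arranged in a square grid of spacing $1/2$. The mouths of these tubes are rounded by adding collars of a fixed shape and of size $b^{-3}$. The union $\Sigma$ of the straight parts of the tubes is the shunt. By Poiseuille's law, its resistance is $8/\pi$ times its length. We choose the gap $g_0$, which stays bounded as $b\to\infty$, such that this resistance is $2\gamma\lambda\Pi_0/Q_0$.

\emph{Bridges.} For $\mu=1,\dots,N$, let
\[
T_\mu x\coloneqq\big(b^8+\ell,\,0,\,(\tfrac\mu{2N}-\tfrac14)b^6\big)+\lambda Ox,
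\]
where $O$ is the rotation by $\pi/2$ about the $x_1$-axis. Seen from above, each of $K^\pm$ overlaps each of $T_\mu K^\pm$ in a rectangle with sides comparable to $\lambda b^6$. At the centers of these four rectangles, we insert coils oriented from $K^+$ to $T_\mu K^+$ and from $T_\mu K^-$ to $K^-$, and switches oriented from $K^+$ to $T_\mu K^-$ and from $T_\mu K^+$ to $K^-$. Both switches have $\alpha=1+\mu/N$. The mouths are rounded by adding collars of unit size.

\emph{Balls.} From each cube $Q$ of the grid $d\mathbb Z^3$ that is contained in $K^\pm$ or in one of the $4N$ pipes, remove the concentric closed ball of radius $M_Qd^3/(6\pi)$. Here, $M_Q$ is the value of $M$ at the center.

The two chambers, the tubes, and the $N$ bridges, without the balls, form the block $\Omega_\emptyset$. For $\omega=\mu_1\dots\mu_n$, put $T_\omega\coloneqq T_{\mu_1}\cdots T_{\mu_n}$ and $\Omega_\omega\coloneqq T_\omega\Omega_\emptyset$. Let $\Omega$ be the union of all blocks and their interfaces. As $N\lambda$ is small, the $N$ subtrees are disjoint. Hence, $\Omega$ is a bounded domain whose boundary is smooth outside the attractor $\cK$ of the maps $T_\mu$, and $\dim\cK=\log N/\log(1/\lambda)\in(1-\eps,1)$.

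Working \emph{in the units of} $\omega$ means that we apply the symmetry of~\eqref{NS} which maps $\Omega_\omega$ onto $\Omega_\emptyset$. Then a block $\Omega_{\omega'}$ has the size $s_{\omega'}\coloneqq\lambda^{|\omega'|-|\omega|}$. For $u\in\L^2_\sigma(\Omega)$, we introduce the following quantities, with all fluxes divided by $Q_0$:
\begin{itemize}
\item $I(u)$ is the downward flux through $K^+$ below the shunt;
\item $V(u)$ is $2\gamma\lambda$ times the flux through $\Sigma$ from $K^+$ to $K^-$;
\item $q_\mu(u)$ is the net flux from the $\mu$th bridge into $T_\mu K^+$.
\end{itemize}
The corresponding fluxes for $K^-$ and $T_\mu K^-$ are $-I(u)$ and $-q_\mu(u)$. Let $I_\mu$ and $V_\mu$ be $\lambda$ and $\lambda^{-2}$ times the quantities $I$ and $V$ of the child $\omega\mu$ in its own units. Conservation of mass in $T_\mu K^+$ gives
\begin{align}\label{mass}
V_\mu=2\Gamma(q_\mu-I_\mu).
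\end{align}

\section{Functional analytic properties of the Stokes operator}

\noindent We work in the units of a fixed word $\omega$. In this section, constants may depend on all parameters except $b$ and $\omega$, unless they are called absolute. Fields are extended by zero, and $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $\L^2$.

\subsection{Restriction to the perforated domain}
The following is a version of the restriction operator in~\cite{Allaire}.

\begin{lemma}\label{restr}
Let $Q$ be a perforated cube of side $d$ with ball $B_a$, and let $d$ be small. There is a linear map $\cC\colon\W^{1,2}(Q)\to\W^{1,2}_0(Q)$ such that $\cC g$ depends only on $g|_{B_{2a}}$, equals $g$ on $B_a$, and is solenoidal if $\dv g=0$ on $B_a$. With an absolute constant,
\begin{align}\label{C1}
d^{-1}\|\cC g\|_{\L^2(Q)}+\|\nabla\cC g\|_{\L^2(Q)}\le C\big(\|\nabla g\|_{\L^2(Q)}+M_Q^{1/2}\|g\|_{\L^2(Q)}\big).
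\end{align}
If $\varphi\in\Wo$, then, with $C$ depending only on $M_Q$,
\begin{align}\label{C2}
\Big|\int_Q\nabla\cC g:\nabla\varphi+M_Q\,g\cdot\varphi\Big|\le Cd^{5/2}\|g\|_{\W^{1,\infty}(Q)}\|\nabla\varphi\|_{\L^2(Q)}.
\end{align}
\end{lemma}

\begin{proof}
Center $Q$ at $0$. By Sobolev's inequality, the means of $g$ over $B_a$, $B_{2a}$, and $Q$ differ by at most $Ca^{-1/2}\|\nabla g\|_{\L^2(Q)}$. Let $\xi$ be the mean over $B_{2a}$. The Stokes flow around the ball moving with velocity $\xi$ has the vector potential $\frac a4(3|x|^{-1}-a^2|x|^{-3})\,\xi\times x$, continued by $\frac12\xi\times x$ in $B_a$. Cut off this potential and the pressure between the radii $d/4$ and $d/2$, and let $g_1$ be the curl of the result. Then $\|\nabla g_1\|^2\le Ca|\xi|^2$.

Next, cut off $g-\xi$ between the radii $a$ and $2a$. Use Bogovski\u{\i}'s operator~\cite[Sect.~III.3]{Galdi} to make the divergence constant in this annulus. The resulting field $g_2$ satisfies $\|\nabla g_2\|\le C\|\nabla g\|_{\L^2(B_{2a})}$. Then $\cC g\coloneqq g_1+g_2$ has the stated properties and satisfies~\eqref{C1}.

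An integration by parts gives $(\nabla g_1,\nabla\varphi)=(f,\varphi)$, where $|f|\le Ca|\xi|d^{-3}$ and, by Stokes' law, $\int f=-6\pi a\xi=-M_Q|Q|\xi$. Now~\eqref{C2} follows from Poincar\'e's inequality and the fact that the mean of $\varphi$ over $Q$ is at most $Ca^{-1/2}\|\nabla\varphi\|_{\L^2(Q)}$.
\end{proof}

We apply $\cC$ in all perforated cubes at once. The last observation in the proof gives $M_Q\|\varphi\|^2_{\L^2(Q)}\le C\|\nabla\varphi\|^2_{\L^2(Q)}$. We have $M\ge r$, and every point of $\Omega_\omega$ lies within $Cd$ of a perforated cube or in a collar or a tube. Hence, for $u\in\Wo$ and with absolute constants,
\begin{align}\label{poinc}
\|u\|_{\L^2(\Omega_{\omega'})}\le Cs_{\omega'}\|\nabla u\|_{\L^2(\Omega_{\omega'})},\qquad\cE\Big(\frac{\text{flux through a pipe}}{Q_0}\Big)^2\le C\int_{\text{pipe}}|\nabla u|^2.
\end{align}
The second inequality refers to the pipes of $\Omega_\omega$. It follows from the first one, applied to a single pipe.

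\subsection{Cutting off a subtree}
Let $\Psi$ be the Poiseuille flow in the tubes with total flux $Q_0$ from $K^+$ to $K^-$. Continue it straight into the chambers and cut it off over the length $b^{-3/2}$. A direct calculation gives
\begin{align}\label{Psi}
\|\Psi\|\le Cb^{-3},\qquad\|\dv\Psi\|\le Cb^{-9/4},\qquad\|\nabla\Psi\|_{\L^2(\Omega\setminus\Sigma)}\le Cb^{-3/4}.
\end{align}
For $u\in\Wo$, an integration by parts in the cross-sections and the Cauchy--Schwarz inequality give
\begin{align}\label{shunt}
\int_\Sigma\nabla u:\nabla\Psi=\cE V(u),\qquad\int_\Sigma|\nabla u|^2\ge\frac{\cE V(u)^2}{2\gamma\lambda}.
\end{align}
For the shunt $\Sigma_\mu$ of a child and its Poiseuille flow $\Psi_\mu$ with flux $Q_0$, the same holds with $V_\mu$ and $2\Gamma$ in place of $V$ and $2\gamma\lambda$.

\begin{lemma}\label{bog}
Let $K$ be an unperforated chamber and let $f\in\L^2(K)$ have mean zero. Put $\|f\|_*\coloneqq\sup\{(f,\phi):\|\nabla\phi\|_{\L^2(K)}\le1\}$. There is $g\in\W^{1,2}_0(K)$, depending linearly on $f$, with $\dv g=f$ and $\|g\|_{\W^{1,2}}\le C(\|f\|+\|f\|_*)$.
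\end{lemma}

\begin{proof}
The Neumann problem provides a tangential field $g_*$ with $\dv g_*=f$ and $\|g_*\|=\|f\|_*$. Take a partition of unity $(\zeta)$ at unit scale. Each function $\dv(\zeta g_*)$ has mean zero. Apply Bogovski\u{\i}'s operator to it in a convex set of unit size and sum up.
\end{proof}

To estimate $\|f\|_*$, let $\|\nabla\phi\|_{\L^2(K)}\le1$, and let $\phi$ have mean zero on the top cube. We use four consequences of the inequalities of Poincar\'e and Sobolev.
\begin{enumerate}[label=(\alph*)]
\item The means $\bar\phi(x_1)$ over the full cross-sections are $O(b^{-2})$, as $K$ has length $b^8$ and cross-sectional area comparable to $b^{12}$.
\item $\|\phi-\bar\phi\|\le Cb^6$.
\item $\int_K\phi\dv\Psi=O(b^{-2})$. Indeed, by~\eqref{Psi}, replacing $\phi$ by its means over the cubes of side $1/2$ at the mouths costs $O(b^{-9/4})$. The average of these means is $O(b^{-3})$ by the trace inequality in the top cube.
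\item The mean of $|\phi|$ over a ball of radius comparable to $b$ in the top or bottom cube is $O(b^{-1/2})$.
\end{enumerate}

Let $\chi=\chi_\omega$ be a function of $x_1$ on $K^\pm$ that increases from $0$ to $1$ in the middle third, with $|\nabla\chi|\le Cb^{-8}$. Extend it by $1$ to the pipes of $\Omega_\omega$ and to all descendants, and by $0$ elsewhere. For $u\in\L^2_\sigma(\Omega)$, the function $I(u)\dv\Psi-u\cdot\nabla\chi$ has mean zero in each of $K^\pm$. Let $g$ be the field given by Lemma~\ref{bog} in the two chambers and define
\[
Su=S_\omega u\coloneqq-I(u)\Psi+(\Id-\cC)g.
\]
Then $\chi u+Su$ is solenoidal and agrees with $u$ below the chambers. Since $I(u)$ is a sum of fluxes through pipes, $|I(u)|\le C\|u\|_{\L^2(\Omega_\omega)}$. Thus, (a)--(c) and~\eqref{Psi} yield
\begin{align}\label{S}
b^2\|Su\|+b^{3/4}\|\nabla Su\|_{\L^2(\Omega\setminus\Sigma)}+\|\nabla Su\|\le C\|u\|_{\L^2(\Omega_\omega)}.
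\end{align}

In a smooth bounded domain, solenoidal fields in $\W^{1,2}_0$ belong to $\W^{1,2}_{0,\sigma}$. By density, $\chi+S$ therefore maps $\Wo$ and $\L^2_\sigma(\Omega)$ into themselves. Moreover, let $f\in\W^{1,2}(\Omega)$ be solenoidal, vanish on $\partial\Omega\setminus\cK$, and have zero net flux through each pair of chambers. Then $f\in\Wo$, because $\sum_{|\omega'|=n}(\chi_{\omega'}+S_{\omega'})f\to0$ in $\W^{1,2}$ by~\eqref{poinc} and~\eqref{S}.

\subsection{Weighted resolvent estimates}
A \emph{weight} is a positive finite sum $\rho=c+\sum c_{\omega'}\chi_{\omega'}$ with $\sup\rho\le\lambda^{-8}\inf\rho$ on each block. Put $\|f\|_\rho\coloneqq\|\rho^{1/2}f\|$ and $Y_\sigma\coloneqq(1+\sigma^2A)^{-1}$. If $\omega_k$ is the $k$th ancestor of $\omega=\omega_0$ and $n=|\omega|$, define
\[
\rho_p\coloneqq\lambda^{pn}+\sum_{k=0}^{n-1}\big(\lambda^{pk}-\lambda^{p(k+1)}\big)\chi_{\omega_k},\qquad p\in\{2,6,-6\}.
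\]

\begin{lemma}\label{res}
Let $b$ be large. Then $\|\IP f\|_\rho\le C\|f\|_\rho$ for all weights. Furthermore, there is $\sigma_0>0$, independent of $b$ and $\omega$, such that, for $\sigma\le\sigma_0$ and $\rho=\rho_p$, every $y\in\Wo$ with
\[
(y,\varphi)+\sigma^2(\nabla y,\nabla\varphi)=(f,\varphi)+\sigma(F,\nabla\varphi),\qquad\varphi\in\Wo,
\]
satisfies $\|y\|_\rho+\sigma\|\nabla y\|_\rho\le C(\|f\|_\rho+\|F\|_\rho)$. In particular, for $u\in\L^2_\sigma(\Omega)$,
\begin{align}\label{Y}
\|u-Y_\sigma u\|_\rho+\sigma\|\nabla Y_\sigma u\|_\rho\le C\min(\|u\|_\rho,\sigma\|\nabla u\|_\rho),
\end{align}
where the second alternative requires $u\in\Wo$.
\end{lemma}

\begin{proof}
Test with $\varphi=\rho y+\sum c_{\omega'}S_{\omega'}y$, where $y=\IP f$ for the first assertion. By~\eqref{S}, $\|\varphi-\rho y\|_{1/\rho}\le Cb^{-2}\|y\|_\rho$. If $\rho=\rho_p$, only blocks of size at least $1$ occur in the sum, so that $\|\nabla\varphi-\rho\nabla y\|_{1/\rho}\le C\|y\|_\rho$. These errors can be absorbed if $b$ is large and $\sigma$ is small. For~\eqref{Y}, take $y=Y_\sigma u$ or $y=u-Y_\sigma u$.
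\end{proof}

\subsection{A localized energy identity}
For $\eta>0$, let $u=u^\eta$ solve the regularized problem
\begin{align}\label{reg}
u'+Au+\IP(\tilde u\cdot\nabla)u=0,\qquad\tilde u\coloneqq Y_\eta u,\qquad u(0)=u_0.
\end{align}
Since $Y_\eta$ maps $\L^2_\sigma(\Omega)$ into $\Wo$, there is a global solution with $u\in\L^2(\Wo)$ and $u'\in\L^2(\Wo^*)$, and it satisfies the energy equality. As $\eta\to0$, a subsequence converges in $\L^2_{\mathrm{loc}}([0,\infty);\L^2)$ to a Leray--Hopf solution, cf.~\cite[Chap.~V]{Sohr}.

\begin{proposition}\label{energy}
Suppose that, in the units of $\omega$, we have $\eta\le\sigma_0$ and
\begin{align}\label{apriori}
\sup_{t\le H}\|u\|_{\rho_2}^2+\int_0^H\|\nabla u\|_{\rho_2}^2\le\Lambda.
\end{align}
Then, for all $t\le H$ and with $C$ independent of $H$,
\[
\Big|\Big[\frac12\int\chi|u|^2\Big]_0^t+\int_0^t\!\!\int\chi|\nabla u|^2-\cE\int_0^tV(u)I(u)\Big|\le Cb^{-1/2}(\Lambda+\Lambda^{3/2}).
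\]
\end{proposition}

\begin{proof}
We test~\eqref{reg} with $\chi u+Su$. The difficult term is $(u',Su)$, because $Su$ is not solenoidal and $\IP Su$ does not vanish on the boundary. Write $\|\cdot\|_\pm$ for the norms with the weights $\rho_{\mp6}$, and put $G\coloneqq\IP S$.

\medskip\noindent\textbf{Step 1: regularity of $G$.} We claim that $\|Gg\|_+\le Cb^{-2}\|g\|_-$ and, for $\sigma\le\sigma_0$,
\begin{align}\label{K}
\|Gg-Y_\sigma Gg\|_++\sigma\|\nabla Y_\sigma Gg\|_+\le Cb^{-1/2}\sigma^{1/2}\|g\|_-.
\end{align}
Let $f=Gg$. Let $\rho$ equal $\lambda^{-8\operatorname{dist}(\omega,\omega')}$ on the pipes of $\Omega_{\omega'}$, where the distance is taken in the tree, and interpolate by means of the functions $\chi_{\omega'}$. Then $\rho_{-6}(1+s_{\omega'}^{-2})\le C\rho$ on $\Omega_{\omega'}$. The truncations of $\rho$ are weights, so that Lemma~\ref{res} and~\eqref{S} give $\|f\|_\rho\le Cb^{-2}\|g\|_-$. Put $h\coloneqq b^{-3}s_{\omega'}$ on $\Omega_{\omega'}$. At the scale $h$, the boundary is uniformly smooth. Since $Sg-f$ is the gradient of a solution to a Neumann problem, the local $\W^{2,2}$-estimate yields
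\[
\|f\|_\rho+\|h\nabla f\|_\rho\le Cb^{-2}\|g\|_-.
\]

By~\eqref{Y}, it suffices to write $f=f_1+f_2$ with $f_2\in\Wo$ and with $\|f_1\|_++\sigma\|\nabla f_2\|_+$ bounded as in~\eqref{K}. If $\sigma\ge b^{-3}$, take $f_1=f$. Otherwise, let $\vartheta\coloneqq b^3\sigma$ and take a partition of unity $(\zeta)$ on the boundary at the scale $h$. As $f$ is tangential, the trace theorem provides local fields $\Phi_\zeta\in\W^{2,2}$ with $\Phi_\zeta=0$ and $\curl\Phi_\zeta=\zeta f$ on the boundary, together with the scale invariant bounds. Cut off $\Phi_\zeta$ at the distance $\vartheta h$ from the boundary, and let $f_1$ be the sum of the curls. Poincar\'e's inequality and the trace inequality in this layer give
\[
\|f_1\|_\rho+\vartheta\|h\nabla f_1\|_\rho\le C\vartheta^{1/2}\big(\|f\|_\rho+\|h\nabla f\|_\rho\big).
\]
The field $f_1$ has no flux through any cross-section, and hence $f_2=f-f_1\in\Wo$. Since $\sigma=\vartheta h/s_{\omega'}$ and $b^{-2}\vartheta^{1/2}=b^{-1/2}\sigma^{1/2}$, the claim follows.

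\medskip\noindent\textbf{Step 2: the time derivative.} We have $(u',\varphi)=(F,\nabla\varphi)$ with $F=u\otimes\tilde u-\nabla u$. By mollifying $u$ and $F$ in time, we may assume in this step that $u'\in\L^2_\sigma(\Omega)$. Put $\sigma_n\coloneqq2^{-n}\sigma_0$, $Y_n\coloneqq Y_{\sigma_n}$, and $a_n\coloneqq\min(\|u\|_-,\sigma_n\|\nabla u\|_-)$. Then $G=Y_0G+\sum_{n\ge1}G_n$ with
\[
G_n\coloneqq(Y_n-Y_{n-1})G=3\sigma_n^2AY_{n-1}Y_nG.
\]
The first expression and~\eqref{K}, and the second one together with~\eqref{Y} and~\eqref{K}, give
\[
\|\nabla G_ng\|_+\le Cb^{-1/2}\sigma_n^{-1/2}\|g\|_-,\qquad|(u,G_ng)|\le Cb^{-1/2}\sigma_n^{1/2}a_n\|g\|_-.
\]
Now, write
\[
(u',G_nu)=(u',G_n(u-Y_nu))-(u,G_nY_nu')+\frac d{dt}(u,G_nY_nu).
\]
Lemma~\ref{res} yields $\|u-Y_nu\|_-\le Ca_n$ and $\|Y_nu'\|_-\le C\sigma_n^{-1}\|F\|_-$. Thus, the first two terms are at most $Cb^{-1/2}\sigma_n^{-1/2}a_n\|F\|_-$. Since $\sum\sigma_n^{-1/2}a_n\le C\|u\|_-^{1/2}\|\nabla u\|_-^{1/2}$, we find that $\int_0^t(u',\chi u+Su)$ differs from $[\frac12\int\chi|u|^2]_0^t$ by at most
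\[
Cb^{-1/2}\Big(\sup_{[0,t]}\|u\|_-^2+\int_0^t\|F\|_-\big(\|u\|_-+\|u\|_-^{1/2}\|\nabla u\|_-^{1/2}\big)\Big).
\]
This estimate survives the removal of the mollification.

Let $X_0\coloneqq\|u\|_{\rho_2}$ and $X_1\coloneqq\|\nabla u\|_{\rho_2}$. By~\eqref{Y}, the corresponding norms of $\tilde u$ are at most $CX_0$ and $CX_1$. Inequality~\eqref{poinc} gives $\|u\|_-\le C\min(X_0,X_1)$. Together with Sobolev's inequality for $\rho_6^{1/4}u$ and $\rho_6^{1/4}\tilde u$, it also gives $\|F\|_-\le C(X_1+X_0^{1/2}X_1^{3/2})$. Hence, the last integrand is at most $C(1+X_0)X_1^2$.

\medskip\noindent\textbf{Step 3: the remaining terms.} By~\eqref{shunt}, we have $\int_\Sigma\nabla u:\nabla Su=-\cE V(u)I(u)$. The other viscous terms that contain $\nabla\chi$ or $Su$ are at most $Cb^{-3/4}X_1^2$ by~\eqref{S} and~\eqref{poinc}. The convective term equals $-\frac12\int|u|^2\tilde u\cdot\nabla\chi+((\tilde u\cdot\nabla)u,Su)$. It is at most $Cb^{-1}X_0X_1^2$, since $\|Su\|_{\L^3}\le Cb^{-1}X_0$.
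\end{proof}

\section{Singular solutions to the Navier--Stokes equations}

\noindent From now on, $\lambda$, $\kappa$, and $\delta$ are regarded as fixed. We write $o_b(1)$ for quantities that tend to zero as $b\to\infty$. We write $o(1)$ for quantities whose iterated upper limit vanishes as first $b\to\infty$, then $d\to0$, $\ell\to\infty$, $W\to\infty$, and finally $P\to\infty$. Both are uniform in $\omega$ and in time. Constants $C$ do not depend on these five parameters.

In the units of $\omega$, let $\Omega^*$ be the union of $\Omega_\omega$ and its children, and put
\[
\Omega'\coloneqq\Omega\setminus\Big(\Sigma\cup\bigcup_\mu\Sigma_\mu\Big),\qquad\xi\coloneqq\chi_\omega-\sum_\mu\chi_{\omega\mu}.
\]

\subsection{Approximate solutions}
Let $j_0\in[0,2]$, and let $V,V_1,\dots,V_N$ be given functions whose norms in $\L^2(0,H)$ are at most a fixed number $\Lambda_1$. Let $j_\mu$ solve $j_\mu'+rj_\mu=\frac12(V-V_\mu)$ with $j_\mu(0)=j_0$. Let $i_\mu$ be given by Lemma~\ref{switch} with $V_{\mathrm s}=\frac12(V+V_\mu)$ and $\alpha=1+\mu/N$. For $\varphi\in\Wo$, define
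\[
\mathcal P(\varphi)\coloneqq\cE\Big(VI(\varphi)-\sum_\mu V_\mu q_\mu(\varphi)\Big).
\]

\begin{lemma}\label{approx}
There are fields $U\in\W^{1,2}(0,H;\Wo)$, supported in $\Omega^*$, and $U_0$, supported outside the shunts in the set $\{\xi=1\}$, and a function $h$ with $\|h\|_{\L^2(0,H)}\le C$ such that the following statements are valid.
\begin{enumerate}[label=\normalfont{(\roman*)}]
\item $q_\mu(U)=j_\mu-i_\mu$. Moreover, $U=-I(U)\Psi$ on $\Sigma$ and $U=q_\mu(U)\Psi_\mu$ on $\Sigma_\mu$.
\item $\|U_0\|_{\L^\infty}\le h$, $\|\nabla U\|\le\cE^{1/2}\min(h,C)$, and $\|U-U_0\|_{\L^3}=o(1)$.
\item $\|U\|_{\L^2(\{\xi<1\})}+\|\nabla U\|_{\L^2(\Omega'\cap\{\xi<1\})}\le o_b(1)\min(h,1)$.
\item For all $\varphi\in\Wo$,
\[
\Big|(U'+(U\cdot\nabla)U,\varphi)+\int_{\Omega'}\nabla U:\nabla\varphi-\mathcal P(\varphi)\Big|\le o(1)\,\cE^{1/2}h\,\|\nabla\varphi\|_{\L^2(\Omega^*)}.
\]
\item $U(0)$ is $j_0$ times a field that is independent of the data, and $\|U(0)\|^2\le CN\cE$ with an absolute constant.
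\end{enumerate}
\end{lemma}

\begin{proof}
Let $h$ be a large multiple of the sum of the norms of $j_\mu$, of the solutions $(J,v,\theta)$ from Lemma~\ref{switch}, and of their time derivatives.

\medskip\noindent\textbf{Step 1: the pipes.} Consider a switch in its own coordinates. Let $Z$ be a $P$-periodic function of $x_1+x_2$ with mean zero, with slope $1$ in the wide stripes and slope $-k$ in the narrow ones. Let $Z_1(t,x_2)$ and $Z_2(x_2)$ be the periodic primitives with mean zero of $\theta-\langle\theta\rangle$ and $M_\delta-\langle M_\delta\rangle$. Let $\mathbf 1$ be the indicator function of the wide stripes, and put $F\coloneqq(1-\beta)F_1+\beta F_2$ and
\[
\psi\coloneqq-vZ+\mathbf 1Z_1,\qquad\phi\coloneqq Fx_2+(E_1-E)Z+v\mathbf 1Z_2.
\]
Inside each stripe, $Je_1+\curl(\psi e_3)$ is the flow that led to~\eqref{cell}. By~\eqref{cell}, the operator $\mathcal N$ maps it to $Ee_1+\nabla\phi$.

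Mollify $Z$ and $\mathbf 1$ at unit scale. Cut off $\psi$ over the distance $P$ near the boundary of the striped part of the pipe. Cut off $\phi$ over the distance $W$ near the two ends of that part. Define $U_0\coloneqq J\zeta_We_1+\curl(\psi e_3)$. Since $|\psi|\le CPh$ and $|\phi|\le CWh$, the fields $U_0$ and $U_0'$ are bounded in $\C^2$ by $Ch$, and $|\nabla\phi|\le Ch$. Moreover, $U_0$ is bounded in $\C^2$ uniformly in time. Hence,
\begin{align}\label{residual}
\mathcal N(U_0)=f(t,x_1)e_1+\nabla\phi+\text{error},\qquad\int_0^\ell f\,dx_1=\Pi_0V_{\mathrm s},
\end{align}
where $f=E$ in the striped part and $f=J'+rJ$ elsewhere. The error is at most $Ch$ and vanishes outside a set of relative volume $C(1/P+P/W+W/\ell)$. Its $\L^2$-norm is thus at most $o(1)\cE^{1/2}h$.

In a coil, put $U_0\coloneqq9J_0j_\mu\zeta_W(3\,\cdot)e_1$. This field has the flux $Q_0j_\mu$ and satisfies~\eqref{residual} with $\phi=0$ and with $\frac12(V-V_\mu)$ in place of $V_{\mathrm s}$. The pressure drops in~\eqref{residual} are the differences of the values $\pm\Pi_0V/2$ on $K^\pm$ and $\pm\Pi_0V_\mu/2$ on $T_\mu K^\pm$. Therefore, testing the terms $fe_1+\nabla\phi$ of all pipes with $\varphi$ gives exactly $\mathcal P(\varphi)$.

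\medskip\noindent\textbf{Step 2: the chambers.} Near each mouth, $U_0=\zeta(t,x')e_1$, where $x'$ is the position relative to the axis. Continue it into the chamber by the solenoidal field
\[
\varrho^{-2}\zeta(t,x'/\varrho)\,(1,\varrho'x'/\varrho).
\]
Here, $\varrho(x_1)$ is smooth, equals $1$ near the pipe, satisfies $|\varrho'|\le1/W$, and grows linearly at the rate $1/W$. Cut this field off between the distances $b$ and $2b$. The continuation is bounded by $Ch$. The $\C^2$-norms of it and of its time derivative on unit cubes have a square sum at most $C(W)h^2$. Its contribution to $\mathcal N(U_0)$ thus has $\L^2$-norm at most $C(W)h=o(1)\cE^{1/2}h$.

Add $-\sum_\mu(i_\mu+j_\mu)\Psi+\sum_\mu(j_\mu-i_\mu)\Psi_\mu$. The divergence of the sum has mean zero in each chamber. Remove it by Lemma~\ref{bog}, and denote the resulting solenoidal field by $U_0+U_1$. By~\eqref{Psi}, (c), and (d), the norms of $U_1$ and $U_1'$ in $\L^2(\Omega)$ and in $\W^{1,2}(\Omega')$ are at most $o_b(1)h$. Those of $U_1$ are also $o_b(1)$ uniformly in time.

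\medskip\noindent\textbf{Step 3: the balls.} Put $U\coloneqq(\Id-\cC)(U_0+U_1)$. By~\eqref{C1} and Sobolev's inequality, the operator $\cC$ from $\W^{1,2}$ to $\L^2\cap\L^3$ has norm at most $Cd^{1/2}$. This gives (i)--(iii) and (v). It also allows us to replace $U$ by $U_0$ in the first term in (iv), because
\[
\|U\otimes U-U_0\otimes U_0\|\le\|U-U_0\|_{\L^3}(\|U\|_{\L^6}+\|U_0\|_{\L^6}).
\]
Finally, sum~\eqref{C2} over the cubes and use that $M$ is piecewise smooth. This shows that $-(\nabla\cC U_0,\nabla\varphi)$ differs from $(MU_0,\varphi)$ by at most $o(1)h\|\nabla\varphi\|_{\L^2(\Omega^*)}$. Hence, (iv) follows from Steps~1 and~2 and~\eqref{poinc}.
\end{proof}

\subsection{The cascade}
Let $U_*$ be the field $U(0)$ for the empty word and $j_0=3/2$, and define
\[
\mathcal U\coloneqq\{u_0\in\Wo:\|\nabla(u_0-U_*)\|<1/b\}.
\]
For all other words, we use $j_0=0$. Let $u_0\in\mathcal U$. By~\eqref{poinc} and Lemma~\ref{approx}, we have in the units of every word $\omega$ that
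\begin{align}\label{initial}
\int\chi_\omega|u_0-U(0)|^2=o_b(1).
\end{align}

\begin{proof}[Proof of Theorem~\ref{cascade}]
Let $u=u^\eta$ solve~\eqref{reg}. We show by induction that, for each $\omega$ and all $\eta$ that are small depending on $\omega$, the following holds in the units of $\omega$:
\begin{enumerate}[label=(\Alph*)]
\item $(V(u),j_0)$ is admissible with a window $[t_0,H]$;
\item $\sup_{t\le H}\int\chi_\omega|u|^2+\int_0^H\!\int\chi_\omega|\nabla u|^2\le C_1N\cE$.
\end{enumerate}
In addition, the windows will be nested in the original time. The constant $C_1$ and the constant $C_0$ below are absolute. We first choose $\lambda$, $L$, and $\kappa$ by Proposition~\ref{ode} and Lemma~\ref{switch}. Then we choose $\delta$ for the bound $\Lambda_1\coloneqq B+(2\Gamma C_1N)^{1/2}$.

\medskip\noindent\textbf{Step 1: the empty word.} The energy equality gives (B), even with $1$ in place of $\chi_\emptyset$. By~\eqref{shunt}, we have $\|V(u)\|^2_{\L^2(0,1)}\le2\gamma C_1N\lambda$, which is small. Hence, (A) holds with $t_0=t_1=0$.

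\medskip\noindent\textbf{Step 2: the energy of a subtree.} Let $\omega\ne\emptyset$, and suppose that (B) holds for all proper ancestors on time intervals that contain $[0,H]$. In the units of $\omega$, the bound for $\omega_k$ becomes $C_1N\cE\lambda^{-k}$. Since $\chi_\omega\le\chi_{\omega_1}$, we obtain~\eqref{apriori} with $\Lambda=C\cE$. By~\eqref{poinc}, $\cE I(u)^2$ is at most an absolute constant times $N\int\chi_\omega|\nabla u|^2$. Proposition~\ref{energy},~\eqref{initial}, and Young's inequality now give, for $t\le H$,
\begin{align}\label{tail}
\begin{aligned}
\int\chi_\omega|u(t)|^2+\int_0^t\!\!\int\chi_\omega|\nabla u|^2&\le C_0N\cE\|V(u)\|^2_{\L^2(0,t)}+o_b(1),\\
\|I(u)\|_{\L^2(0,t)}&\le C_0N\|V(u)\|_{\L^2(0,t)}+o_b(1).
\end{aligned}
\end{align}
In particular, (A) implies (B) if $C_1\ge3C_0B^2$.

\medskip\noindent\textbf{Step 3: comparison with the laminar flow.} Suppose that (A) and (B) hold for $\omega$ and its ancestors. By (B) and~\eqref{shunt}, the functions $V=V(u)$ and $V_\mu=V_\mu(u)$ have norms at most $\Lambda_1$ in $\L^2(0,H)$. Let $U$ be the corresponding field from Lemma~\ref{approx}, and put $z\coloneqq u-U$. As in Step~2, the bound~\eqref{apriori} holds on $[0,H]$ for $\omega$ and, after rescaling, for its children. In particular, $\int_0^H\|\nabla z\|_{\rho_2}^2\le C\cE$.

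Subtract the identities of Proposition~\ref{energy} for the children from the one for $\omega$. By~\eqref{shunt} and~\eqref{mass}, we have $\int_{\Sigma_\mu}|\nabla u|^2\ge\cE V_\mu(q_\mu(u)-I_\mu(u))$. Hence,
\[
\Big[\frac12\int\xi|u|^2\Big]_0^t+\int_0^t\!\!\int_{\Omega'}\xi|\nabla u|^2\le\int_0^t\mathcal P(u)+o_b(1).
\]
Testing~\eqref{reg} with $U$ and using~\eqref{shunt} and Lemma~\ref{approx}~(i) gives
\[
[(u,U)]_0^t+\int_0^t\Big(-(u,U')+\int_{\Omega'}\nabla u:\nabla U+((\tilde u\cdot\nabla)z,U)\Big)=\int_0^t\mathcal P(U).
\]
From the inequality, we subtract this identity and the relation in Lemma~\ref{approx}~(iv) with $\varphi=z$. The terms with $\mathcal P$ cancel. By Lemma~\ref{approx}~(iii) and~\eqref{initial}, we arrive at
\[
\frac12\int\xi|z(t)|^2+\int_0^t\!\!\int_{\Omega'}\xi|\nabla z|^2\le\int_0^t\big(((\tilde u-U)\cdot\nabla)z,U\big)+o(1)\cE.
\]
Since $\|\tilde u-u\|_{\L^3}\le C\eta^{1/2}\|\nabla u\|$, we may replace $\tilde u-U$ by $z$ if $\eta$ is small depending on $\omega$. By Lemma~\ref{approx}~(ii) and Sobolev's inequality for $\rho_2^{1/2}z$, we may then replace the last factor $U$ by $U_0$. The remaining integrand is at most
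\[
\frac12\int_{\Omega'}\xi|\nabla z|^2+\frac{h^2}2\int\xi|z|^2.
\]
The norm $\|h\|_{\L^2(0,H)}$ is bounded independently of $H$, $P$, $W$, $\ell$, $d$, and $b$. Gronwall's lemma therefore yields $\int_0^H\!\int_{\Omega'}\xi|\nabla z|^2=o(1)\cE$. By~\eqref{poinc}, we conclude that $\|q_\mu(z)\|_{\L^2(0,H)}=o(1)$.

\medskip\noindent\textbf{Step 4: the children.} By~\eqref{mass} and Lemma~\ref{switch}, the functions $j_\mu$, $i_\mu$, and $\Vo=V_\mu$ solve~\eqref{circuit} with $\Io=I_\mu(u)-q_\mu(z)$. The second inequality in~\eqref{tail} for the child $\omega\mu$ reads in the units of $\omega$
\[
\|I_\mu(u)\|_{\L^2(0,t)}\le C_0N\lambda^3\|V_\mu\|_{\L^2(0,t)}+o_b(1),\qquad t\le H.
\]
We now fix $P$, $W$, $\ell$, $d$, and $b$ such that~\eqref{load} holds and such that the errors in Step~2 are small. This choice is independent of $\omega$. Proposition~\ref{ode} gives (A) for all children, with separated windows inside that of $\omega$. By Step~2, the induction is complete.

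\medskip\noindent\textbf{Step 5: the limit.} Choose $\eta\to0$ along a sequence such that $u^\eta$ converges to a Leray--Hopf solution and such that the window of each word converges. Let $\cJ_\omega$ be the limit in the original time. The inclusions and distances from Proposition~\ref{ode} persist. If $\omega\ne\emptyset$, then $p(H)\ge1$ and $|p(t_0)|\le p_0$, so that $\int_{t_0}^H|V(u^\eta)|\ge1/2$. In the units of $\omega$, the quantity $|V(u^\eta)|$ is at most a fixed multiple of $\int_\Sigma|u^\eta|$. Passing to the limit and scaling back gives~\eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $D\coloneqq\log N/\log(1/\lambda)>1-\eps$. Each infinite word determines a point $x\in\cK$ and a time $t\in\bigcap\cJ_\omega$, where $\omega$ runs through its initial segments. Distinct words give distinct points and times. By~\eqref{lower} and H\"older's inequality, we have for $|\omega|=n\ge1$ and $1\le q\le\infty$ that
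\begin{align}\label{Lq}
\frac1{|\cJ_\omega|}\int_{\cJ_\omega}\|u\|_{\L^q(\Omega_\omega)}\ge c\lambda^{n(3/q-1)}.
\end{align}

\emph{Ad (i):} By~\eqref{Lq} with $q=6$, all of these times are singular. Let a probability measure on them assign the mass $N^{-n}$ to each interval of generation $n$. An interval of length in $(\lambda^{2n+2},\lambda^{2n}]$ meets at most three intervals of that generation. Its mass is thus at most a constant times its length to the power $D/2$. Hence, the dimension is at least $D/2$.

\emph{Ad (ii):} The block $\Omega_\omega$ lies within a fixed multiple of $\lambda^n$ of $x$. Unboundedness follows from~\eqref{Lq} with $q=\infty$. The case $q=2$ and~\eqref{poinc} give $\int_{\cJ_\omega}\int_{\Omega_\omega}|\nabla u|^2\ge c\lambda^n$, which implies~\eqref{CKN}.

\emph{Ad (iii):} Sum the $s$th powers of~\eqref{Lq} over the $N^n$ disjoint intervals of generation $n$. This gives $\int_0^1\|u\|_{\L^q}^s\ge c\lambda^{n(2-D+s(3/q-1))}$, and the exponent is negative. The last assertion follows by Sobolev's inequality.
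\end{proof}

\appendix
\section{The proof of Proposition~\ref{ode}}\label{appA}

\noindent Constants $C$ depend only on $C_0$, and $o_\lambda(1)$ denotes terms that tend to zero with $\lambda$.

\medskip\noindent\textbf{Step 1: a priori bounds.} Multiplying the equations for $j$ and $i$ by $2j$ and $2i$ gives
\[
(\partial_t+2r)\big(j^2+\tfrac19i^2\big)+2\Gamma Ri^2+\frac{\Vo^2}{2\Gamma}=V(i+j)-\Vo\Io+2ei.
\]
By~\eqref{load}, the functions $i$ and $j$ are bounded by $C$ in $\L^2\cap\L^\infty$, and $\|\Vo\|_{\L^2}\le C/\lambda$. Hence, $\|\Io\|_{\L^2}\le CN\lambda^2$. With $q\coloneqq j-i$, we also have
\begin{align*}
(\partial_t+r+10\Gamma)q&=-4V+10\Gamma\Io+9\Gamma Ri-9e,\\
(\partial_t+r)(j+\tfrac19i)&=V+e-\Gamma Ri.
\end{align*}
Let $t^*$ be the first time with $|w|=1$, or $H$ if there is none. Let $\bar t\le t^*$ be maximal with $\Gamma\|Ri\|_{\L^2(0,\bar t)}\le\lambda$. On $(0,\bar t)$, the first equation gives $\|\Vo\|_{\L^2}\le C+C\Gamma\|\Io\|_{\L^2}$. By~\eqref{load}, both norms on the right can be absorbed or bounded, and we obtain
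\begin{align}\label{quiet}
\|\Vo\|_{\L^2(0,\bar t)}\le C,\qquad|i-p|+|j-p|\le C\lambda\quad\text{on }[0,\bar t].
\end{align}

\medskip\noindent\textbf{Step 2: the time of release.} In this step, all times are at most $\bar t$. On $[0,t_0]$, we have $|i|\le2p_0<i_0/10$ if $t_0>0$, so that $|w|\le L\e^{-\kappa}$ by~\eqref{law}. After $t_0$, we have $i\ge p_0/4$. Hence, $w$ becomes nonnegative within a time $O(1/\kappa)$ and stays so. From then on, and as long as $w\le1/L$, the law~\eqref{law} gives
\[
w'=\kappa\alpha(gw+\e^{-\kappa}f),\qquad|g-(8p-i_0)|\le C\lambda,\qquad(CL)^{-1}\le f\le CL.
\]
Define the function
\[
\Phi(t)\coloneqq\max_{t_0\le s\le t}\int_s^t(8p-i_0),
\]
which depends only on $(V,j_0)$ and has Lipschitz constant at most $C$. For large $\kappa$, Duhamel's formula shows that
\begin{align}\label{timer}
\big|\kappa^{-1}\log(1+\e^\kappa|w(t)|)-\alpha\Phi(t)\big|\le C\lambda
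\end{align}
from $t_0$ until $w$ reaches $1/L$. Since $\alpha\Phi\le0.48$ on $[t_0,t_1]$, we have $|w|\le\e^{-\kappa/3}$ and $R\le10\e^{-\kappa/3}$ up to the time $t_1$.

After $t_1$, we have $i\ge1/2$ and $R\ge(\e^{-\kappa}+|w|)/12$. Thus, $w'\ge\kappa Ri/2\ge\kappa(\e^{-\kappa}+|w|)/48$. It follows that $\int_{t_1}^{\bar t}Ri\le4/\kappa$, and that $w$ passes from $1/L$ to $1$ within the time $48\kappa^{-1}\log L$. Altogether, $\|Ri\|_{\L^2(0,\bar t)}\to0$ as $\kappa\to\infty$, so that $\bar t=t^*$. As $\Phi'\ge7p\ge7$ after $t_1$, we conclude from~\eqref{timer} that
\begin{align}\label{release}
t_1<t^*<t_0+\tfrac12,\qquad w(t^*)=1,\qquad|\Phi(t^*)-1/\alpha|\le C\lambda.
\end{align}
In particular, $t^*\ge1/C$. Moreover, the times $t^*$ for two values of $\alpha$ as in the proposition differ by at least $(1/(4N)-C\lambda)/C\ge3\lambda^2$.

Put $a\coloneqq p(t^*)\ge1$. We claim that $a\le2B^{2/3}$, and we may assume that $a\ge4$. We have $p(t_1)\le2$ and $p(s)\ge a-B\sqrt{t^*-s}$ on $[t_1,t^*]$. Hence, $p\ge a/2$ on a subinterval of length $a^2/(4B^2)$. This gives $7a^3/(8B^2)\le\Phi(t^*)\le2$, which proves the claim.

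\medskip\noindent\textbf{Step 3: the discharge.} Use the variable $s=(t-t^*)/\lambda^2\in[0,2]$. Let $(\bar\jmath,\bar\imath)$ solve
\[
\bar\jmath\,'=-\gamma(\bar\jmath-\bar\imath),\qquad\tfrac19\bar\imath\,'=\gamma(\bar\jmath-\bar\imath)-\gamma R\bar\imath,\qquad\bar\jmath(0)=\bar\imath(0)=a,
\]
with the same function $R$. By Step~1, $(j,i)$ solves this system up to errors of size $CN\lambda$ in $\L^2(0,2)$. Therefore, $|j-\bar\jmath|+|i-\bar\imath|=o_\lambda(1)$, and
\[
\lambda^2\Vo=-2\bar\jmath\,'+o_\lambda(1)\quad\text{in }\L^2(0,2).
\]
Since $0\le R\le1$, the region $0\le\bar\jmath/2\le\bar\imath\le\bar\jmath$ is invariant. In particular, $\bar\jmath$ is non-increasing. As long as $\bar\jmath\ge a/20$, we have $i\ge1/50$. Then $w'>0$ near $w=1$, so that $w\ge1$ and $R\ge1/6$. Consequently,
\[
(\bar\jmath+\tfrac19\bar\imath)'=-\gamma R\bar\imath\le-\tfrac{3\gamma}{40}(\bar\jmath+\tfrac19\bar\imath)
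\]
during this time. As $\gamma\tau=50$, we find that $\bar\jmath(\tau)\le a/20$.

\medskip\noindent\textbf{Step 4: admissibility of the output.} Let $\hat V\coloneqq\lambda^2\Vo(\lambda^2\,\cdot)$, and let $\hat p$ be the function $p$ for the pair $(\hat V,0)$. By~\eqref{quiet}, the $\L^2$-norm of $\hat V$ before $s=0$ is at most $C\lambda$, and so $|\hat p|\le C\lambda$ there. On $[0,2]$, we have $0\le-2\bar\jmath\,'\le\gamma a$ and $\int-2\bar\jmath\,'\le2a$. Hence,
\[
\|\hat V\|_{\L^2}\le\sqrt{2\gamma}\,a+o_\lambda(1)\le B.
\]
The function $y\coloneqq\frac95(a-\bar\jmath)$ is non-decreasing, with $y(0)=0$ and $y(\tau)\ge1.7$. It satisfies
\[
\e^{-2r}y-o_\lambda(1)\le\hat p\le y+o_\lambda(1)\quad\text{on }[0,2].
\]
Thus, $(\hat V,0)$ is admissible if we take for $t_0$ and $t_1$ the first times at which $y$ equals $\frac34p_0$ and $1.1$, respectively. The window satisfies $\lambda^2\cJ_{\mathrm o}\subset[t^*,t^*+2\lambda^2]$. Together with~\eqref{release} and the separation of the times $t^*$, this completes the proof.\qed

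\section{The proof of Lemma~\ref{switch}}\label{appB}

\noindent\textbf{Step 1: the stationary resistance.} For $v\in\IR$, let $\psi_v$ be the $1$-periodic solution to $v\psi'-\psi''+m\psi=1$. Then $0<\psi_v\le1$ and $\langle m\psi_v\rangle=1$. Put $\mathsf R(v)\coloneqq1/\langle\psi_v\rangle\ge1$. Dividing the equation by $\psi_v$ and using Jensen's inequality gives $\mathsf R(v)\le\langle m\rangle=\e^\kappa$.

The function $v\psi_v-\psi_v'$ has the derivative $1-m\psi_v$, and hence oscillation at most $1$. Inverting $v-\partial_y$ shows that $\psi_v$ has oscillation at most $1/|v|$. Since $\min\psi_v\le\e^{-\kappa}$, we get $\psi_v\le\e^{-\kappa}+1/|v|$. Therefore,
\begin{align}\label{R1}
\tfrac13\min(1+|v|,\e^\kappa)\le\mathsf R(v)\le\e^\kappa.
\end{align}

Next, we claim that there is $L_0=L_0(\lambda)$ such that, for $\kappa\ge L_0$ and $|v|\le\e^\kappa/L_0$,
\begin{align}\label{R2}
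(8-\lambda)|v|+1/L_0\le\mathsf R(v)\le(8+\lambda)|v|+L_0.
\end{align}
Otherwise, there are counterexamples with $L_0\to\infty$, $\kappa\to\infty$, and $v\e^{-\kappa}\to0$. By reflection, assume that $v\ge0$, and pass to a subsequence.

If $v\to v_\infty<\infty$, then $\psi_v$ is bounded in $\W^{1,2}$. Its uniform limit vanishes on $[1/2,1]$ and solves $v_\infty\psi'-\psi''+\psi=1$ on $(0,1/2)$. There it is positive and at most $y/v_\infty$. Thus, $\mathsf R(v)$ has a finite limit that is at least $\max(8v_\infty,1)$, a contradiction.

If $v\to\infty$, then $v\psi_v$ is bounded. Its weak limit $\psi\ge0$ vanishes on $(1/2,1)$, satisfies $\psi'\le1$ on the circle, and satisfies $\psi'=1$ on $(0,1/2)$. Hence, $\psi=y$ on $(0,1/2)$ and $\mathsf R(v)/v\to8$, which is again a contradiction.

\medskip\noindent\textbf{Step 2: solvability.} With $D\coloneqq\langle M_\delta\theta\rangle$, the system~\eqref{cell} gives $E_1=J'-v'+D$ and
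\begin{align}\label{vJ}
\tfrac2\beta v'+(\langle M_\delta\rangle+2k\nu)v=D-\nu J,\qquad E=J'+(1-\beta)(D+\nu v)+\beta\nu J.
\end{align}
Thus,~\eqref{cell} is a semilinear parabolic system for $(J,v,\theta-\langle\theta\rangle)$. The relation $E_1-F_1=E_2-F_2$ implies that
\[
EJ=(1-\beta)\big(E_1(J-v)+F_1v\big)+\beta\big(E_2(J+kv)-F_2kv\big).
\]
Hence, multiplying the last line of~\eqref{cell} by $J$ gives an energy identity with the power $9J_0V_{\mathrm s}J$. Its energy controls $J$, $v$, and $\langle\theta^2\rangle$. Its dissipation is at least
\[
(1-\varsigma)rJ^2+\varsigma(1-\beta)\langle\theta_y^2+M_\delta\theta^2+M_\delta v^2\rangle.
\]
This gives global existence and bounds in $\L^2\cap\L^\infty$ with respect to time that are independent of $H$. The transport term $v\theta_y$ is skew-symmetric in each space $\W^{n,2}$. By induction on $n$, the function $\theta$ is therefore bounded in $\L^2(\W^{n,2})\cap\L^\infty(\W^{n,2})$. The equations then give the bounds on the time derivatives.

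\medskip\noindent\textbf{Step 3: the limit of small $\delta$.} Constants may now depend on $\lambda$, $\kappa$, and $\Lambda$, but not on $\delta$ or $H$. Put
\[
w_0\coloneqq\delta\e^{-\kappa}v,\qquad\vartheta(t,y)\coloneqq\theta(t,\delta y)/J_0,\qquad\mathsf D\coloneqq\e^{-\kappa}\langle m\vartheta\rangle.
\]
By~\eqref{vJ} and the choice of $\beta$, $\nu$, $\varsigma$, and $J_0$, we have
\begin{gather*}
\tfrac19(i'+ri)+\Gamma\mathsf D=V_{\mathrm s}+O(\delta)(|i|+|w_0|+|\mathsf D|),\\
w_0'=\kappa\alpha(\mathsf D-i_0w_0)+O(\delta)(|i|+|w_0|),\\
\delta^2\vartheta'+\e^\kappa w_0\vartheta_y-\vartheta_{yy}+m\vartheta=\text{const}(t),\qquad\langle\vartheta\rangle=i-\frac{\delta\e^\kappa}{2\kappa}w_0.
\end{gather*}
The energy identity bounds $i$ and $\mathsf D$ in $\L^2$, because $\mathsf D^2\le\e^{-\kappa}\langle m\vartheta^2\rangle$. The first two equations then bound $i$ and $w_0$ in $\W^{1,2}(0,H)$.

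Let $\Theta\coloneqq\psi_v/\langle\psi_v\rangle$, evaluated at $v=\e^\kappa w_0(t)$. The function $\vartheta-\langle\vartheta\rangle\Theta$ has mean zero. It solves the third equation with the additional force $-\delta^2(\langle\vartheta\rangle\Theta)'$. Testing this equation with the function itself shows that its norm in $\L^2(\L^2)$ is $O(\delta)$. With $R\coloneqq\e^{-\kappa}\mathsf R(\e^\kappa w_0)$, we conclude that $\|\mathsf D-Ri\|_{\L^2}=O(\delta)$.

This is the equation for $i$ in~\eqref{circuit}, with $\|e\|_{\L^2}=O(\delta)$. Finally, let $w$ solve $w'=\kappa\alpha(Ri-i_0w)$ with $w(0)=0$. Then $|w-w_0|=O(\delta)$ uniformly in time. For small $\delta$, the estimates~\eqref{R1} and~\eqref{R2} imply~\eqref{law} with $L=2L_0$.\qed

\end{document}
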